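\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{\bf Theorem}[subsection]
\newtheorem{prop}[theorem]{\bf Proposition}
\newtheorem{cor}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{definition}[theorem]{\bf Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathcal Z}
\newcommand{\R}{\mathcal R}
\newcommand{\git}{/\!\!/}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\reg}{\mathrm{reg}}

\title[The lifting problem]{Invariant differential operators and the lifting problem for reductive quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

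\begin{document}
\parindent=0pt
\parskip=4pt

\begin{abstract}
{\bf Let $V$ be a representation of a complex reductive group $G$, with principal isotropy group $H$. We prove that every differential operator on $V\git G$ is the radial component of an invariant operator on $V$ if and only if $H$ is normal in $G$ and $V^H$ is a $2$-large $G/H$-module. This is the converse of a theorem of G.~Schwarz, and it solves the lifting problem for all smooth affine $G$-varieties.}
\end{abstract}

\maketitle

\section{Introduction}

Let a complex reductive group $G$ act on a smooth irreducible affine variety $X$. A $G$-invariant differential operator on $X$ preserves the invariant functions. It therefore induces a differential operator on the quotient, its {\it radial component}, and we get a homomorphism
$$\delta: D(X)^G\longrightarrow D(X\git G).$$
The {\it lifting problem} asks for which actions $\delta$ is onto. It is basic to the study of $D(X\git G)$, because $D(X)^G$ has good ring-theoretic properties, whereas the operators on a singular variety are hard to reach directly.

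For a finite linear group, $\delta$ is onto exactly when there are no pseudo-reflections (\cite{Kantor}, \cite{Levasseur-81}). Tori were studied by Musson (\cite{Musson}), and the classical rings of invariants by Levasseur and Stafford (\cite{LS}). The general theory is due to Schwarz (\cite{Schwarz}). He introduced the {\it $2$-large} actions, which are defined by inequalities on the dimensions of certain strata (Definition \ref{def-large}). He proved that for these actions every operator lifts to an operator of the same order. A short proof, by way of Hamiltonian reduction, was recently given by Fu and Liu (\cite{Fu-Liu}).

In the other direction, Schwarz showed that a stratum of codimension one in the quotient is an obstruction. The model case is a representation with a one dimensional quotient. There the image of $\delta$ is a quotient of a Smith algebra (\cite{Levasseur}, \cite{Rubenthaler}), and it is in general smaller than the Weyl algebra. For polar representations the image lies in a spherical Cherednik algebra (\cite{BLNS}). But $\delta$ can also fail to be onto when there is no stratum of codimension one (Example \ref{ex-grass}). As far as we know, no necessary and sufficient condition was available for a general reductive group. Nor was it known whether surjectivity of $\delta$ forces surjectivity in each order.

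We settle both questions. For a $G$-module $V$ with principal isotropy group $H$ we prove that
\begin{center}
{\it $\delta$ is onto if and only if $H$ is normal in $G$ and $V^H$ is a $2$-large $G/H$-module.}
\end{center}
When this holds, every operator lifts without increase of order. When it fails, $D(V\git G)$ is not even a finitely generated module over the image of $\delta$. Thus Schwarz's sufficient condition accounts for every case in which lifting is possible. The proof uses no classification.

The paper is arranged as follows.

Section 2 is geometric. We show that $2$-largeness can be detected on the principal component of the symplectic reduction of $V\oplus V^*$. It holds as soon as this component has no divisor lying over the non-principal locus of $V\git G$ (Theorem \ref{th-geometric}). We also show that $H$ is normal whenever $V^H$ is $2$-large (Proposition \ref{prop-normal}).

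In section 3 we study the algebra of radial components of an arbitrary representation. The radial component of an operator may have lower order than the operator itself. We prove that its symbol is nevertheless integral over the ring of invariant symbols (Theorem \ref{th-integral}).

Section 4 contains the main result, Theorem \ref{th-main}. The key step attaches to a divisor as above an equivariant $D$-module. Its invariants are too large to be compatible with the Hartogs property of $D(V\git G)$.

In section 5 we pass to arbitrary smooth affine varieties. We also show that the lifting property of a faithful module with finite principal isotropy is inherited by all reductive subgroups, and we give examples.

\section{Quotients and moment maps}

The base field is $\C$, and reductive groups may be disconnected. The empty set has dimension $-\infty$. Throughout, $V$ is a $G$-module of dimension $n$, $\pi:V\to Y=V\git G$ is the quotient map, and $r=\dim Y$. The variety $Y$ is normal.

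\subsection{Principal isotropy groups}\hfill

We recall some consequences of Luna's slice theorem (\cite{Luna-slices}). There is a reductive subgroup $H$, the {\it principal isotropy group}, such that the stabilizer of any closed orbit contains a conjugate of $H$. The closed orbits with stabilizer conjugate to $H$ form a smooth dense open subset $Y_\pr$ of $Y$. Put $V_\pr=\pi^{-1}(Y_\pr)$. The map $V_\pr\to Y_\pr$ is smooth, and it is a principal $G$-bundle when $H=\{1\}$. If $v\in V^H\cap V_\pr$, then $Gv$ is closed, $G_v=H$, and the slice representation is
\begin{equation}\label{eq-slice}
V/\g v=\C^r\oplus U,\qquad \text{with $H$ trivial on $\C^r$ and } \C[U]^H=\C .
\end{equation}

Let $N$ be the normalizer of $H$, and put $\bar G=N/H$ and $\bar V=V^H$. By \cite{LR}, restriction is an isomorphism $\C[V]^G\simeq \C[\bar V]^{\bar G}$, so $Y$ is also the quotient of $\bar V$. By \cite{Luna-adh}, a point of $\bar V$ has a closed $G$-orbit if and only if it has a closed $\bar G$-orbit.

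\begin{lemma}\label{lem-principal}\hfill

$1)$ Suppose that $Gv$ is closed. Then $v\in V_\pr$ if and only if the differentials at $v$ of the invariant polynomials span a space of dimension at least $r$.

$2)$ The $\bar G$-module $\bar V$ has trivial principal isotropy group, and $\bar V_\pr=\bar V\cap V_\pr$.
\end{lemma}

\begin{proof}
1) The condition is necessary because $\pi$ is smooth over $Y_\pr$. Conversely, these differentials are $G_v$-fixed linear forms on the slice $W=V/\g v$. So the condition gives $\dim W^{G_v}\geq r=\dim W\git G_v$. Then every closed orbit in $W$ is a fixed point, and $v\in V_\pr$ by the slice theorem.

2) For $v\in \bar V$ the differentials of the invariants lie in $(V^*)^H=\bar V^*$. So the criterion in 1) is the same for $V$ and for $\bar V$, and the two principal strata of $Y$ agree. A point of $\bar V\cap V_\pr$ has stabilizer $H$ in $G$, hence trivial stabilizer in $\bar G$.
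\end{proof}

\subsection{The moment map and $2$-large modules}\hfill

Let $\V=V\oplus V^*$, with its symplectic form $\omega$. The moment map $\mu:\V\to\g^*$ is given by $\mu(v,\xi)(x)=\langle \xi,xv\rangle$. Let $\Z=\mu^{-1}(0)$ be the zero scheme and $M=\Z\git G$ the symplectic reduction. We write
$$\Z\stackrel{p}{\longrightarrow} M\stackrel{q}{\longrightarrow} Y$$
for the quotient map and the map induced by $(v,\xi)\mapsto v$.

\begin{definition}[\cite{Schwarz}]\label{def-large}
Put $V_{(j)}=\{v\in V\,|\,\dim G_v=j\}$. The module $V$ is {\rm $2$-large} if $H$ is finite, if $\codim (V\setminus V_\pr)\geq 2$, and if $\codim V_{(j)}\geq j+2$ for all $j\geq 1$.
\end{definition}

Suppose that $H=\{1\}$, so that $r=n-\dim G$. Let $\Z_\pr$ and $M_\pr$ be the preimages of $Y_\pr$ in $\Z$ and in $M$. Then $\Z_\pr$ is a vector bundle of rank $r$ over $V_\pr$, and $M_\pr=\Z_\pr/G=T^*Y_\pr$. Their closures $\Z_0$ and $M_0=p(\Z_0)$ are irreducible components of $\Z$ and $M$, of dimensions $n+r$ and $2r$. The fiber of $\Z$ over a point of $V_{(j)}$ has dimension $r+j$. Therefore
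\begin{equation}\label{eq-large}
V \text{ is $2$-large}\iff \dim(\Z\setminus\Z_\pr)\leq n+r-2 .
\end{equation}
The scheme $\Z$ is defined by $\dim G$ equations, so all its components have dimension at least $n+r$. If $V$ is $2$-large, $\Z$ is thus an irreducible complete intersection which is smooth in codimension one. In particular it is normal.

\subsection{Symplectic leaves}\hfill

Here $H$ is arbitrary. For a subgroup $L$ of $G$, let $\Z_{(L)}$ be the set of points of $\Z$ whose orbit is closed and whose stabilizer is conjugate to $L$. Put $M_{(L)}=p(\Z_{(L)})$. The following facts are well known (\cite[\S 2.3]{Losev}, \cite{Mayrand}). They come from applying Marsden--Weinstein reduction to the action of $N_G(L)/L$ on $\V^L$.

\begin{prop}\label{prop-leaves}
The sets $M_{(L)}$ form a finite partition of $M$. Both $\Z_{(L)}$ and $M_{(L)}$ are smooth and locally closed. The variety $M_{(L)}$ has a symplectic form whose pull-back to $\Z_{(L)}$ is the restriction of $\omega$. The Hamiltonian vector fields of the elements of $\C[\V]^G$ are tangent to $M_{(L)}$ and span its tangent spaces.
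\end{prop}

The connected components of the $M_{(L)}$ are the {\it leaves}, and $\omega_{\mathcal L}$ denotes the form on a leaf $\mathcal L$. A closed Poisson subvariety of $M$ is a union of leaves. So an irreducible one has even dimension.

When $H=\{1\}$ we put $M_0^\circ=M_0\cap M_{(\{1\})}$. This set is open in $M$, and the scheme $M$ is smooth along it, because $\mu$ is a submersion at points with finite stabilizer. Its complement in $M_0$ is a union of smaller leaves, so
\begin{equation}\label{eq-open-leaf}
\dim (M_0\setminus M_0^\circ)\leq 2r-2 .
\end{equation}

The next lemma extends the description of $\omega_{\mathcal L}$ to orbits that are not closed. It is the usual argument for the isotropy of nilpotent fibers (compare \cite{Losev}).

\begin{lemma}\label{lem-descent}
Let $\mathcal D\subset \Z$ be an irreducible closed subvariety, stable under the identity component $G^0$. Let $\mathcal L$ be the leaf that contains a dense open subset of $p(\mathcal D)$. Then $\omega=p^*\omega_{\mathcal L}$ on a dense open subset of $\mathcal D$.
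\end{lemma}

\begin{proof}
Say $\mathcal L\subset M_{(L)}$. A one-parameter subgroup $\lambda$ of a fixed maximal torus of $G^0$ defines sums of weight spaces $\V_{\geq0}=\V_0\oplus\V_{>0}$ and a projection $\ell:\V_{\geq 0}\to\V_0$. Only finitely many such decompositions occur. By the Hilbert--Mumford criterion, every point of $\mathcal D\cap p^{-1}(\mathcal L)$ is $G^0$-conjugate to a point $z$ such that $z\in\V_{\geq0}$ and $\ell(z)\in \Z_{(L)}$ for some $\lambda$. Hence, for some $\lambda$, there is a smooth irreducible locally closed subset $\mathcal D'\subset \mathcal D\cap\V_{\geq0}$ with the following properties: $\ell(\mathcal D')\subset \Z_{(L)}$, $p(\mathcal D')\subset\mathcal L$, and the action map $a:G^0\times\mathcal D'\to\mathcal D$ is dominant.

Since $\mu$ vanishes on $\mathcal D$, vectors tangent to the orbits lie in the kernel of $\omega|_{\mathcal D}$. So $a^*\omega$ is the pull-back of $\omega|_{\mathcal D'}$ under the second projection. Since $\V_{>0}$ is the radical of $\omega|_{\V_{\geq 0}}$, and $p\circ \ell=p$, we have on $\mathcal D'$
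$$\omega=\ell^*\omega=\ell^*p^*\omega_{\mathcal L}=p^*\omega_{\mathcal L}.$$
Thus $a^*\omega=a^*p^*\omega_{\mathcal L}$, and the lemma follows because $a$ is dominant.
\end{proof}

\subsection{A criterion for $2$-largeness}\hfill

We use Grothendieck's connectedness theorem (\cite[Exp.~XIII, Th.~2.1]{SGA2}) in the following form. Suppose that a cone in $\C^m$ is defined by $k$ homogeneous equations, and that its irreducible components are divided into two non-empty families. Then the unions of the two families meet in dimension at least $m-k-1$.

\begin{theorem}\label{th-geometric}
Suppose that $H=\{1\}$ and that $\dim(M_0\setminus M_\pr)\leq 2r-2$. Then $V$ is $2$-large.
\end{theorem}

\begin{proof}
Assume that $V$ is not $2$-large.

{\it Step 1. The set $\Z_0\setminus \Z_\pr$ has an irreducible component $\mathcal D$ of dimension $n+r-1$.}

If $\Z_0$ is the only component of $\Z$, this is \eqref{eq-large}. Otherwise, by the connectedness theorem, $\Z_0$ meets the union of the other components in dimension at least $2n-\dim G-1=n+r-1$. This intersection misses $\Z_\pr$.

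{\it Step 2. The image of $\mathcal D$ is generically symplectic.}

The variety $\mathcal D$ is $G^0$-stable, and $S=p(\mathcal D)$ is an irreducible closed subset of $M_0\setminus M_\pr$. Let $\mathcal L$ be the leaf containing a dense open subset of $S$. As $\mathcal D$ has codimension $n-r+1$ in $\V$, the rank of $\omega$ at its smooth points is at least $2n-2(n-r+1)=2r-2$. By Lemma \ref{lem-descent}, the generic rank of $\omega_{\mathcal L}$ on $S$ is at least $2r-2$.

The hypothesis now forces $S$ to be an irreducible component of $M_0\setminus M_\pr$, of dimension $2r-2$. Choose a smooth dense open subset $S^\circ\subset S\cap\mathcal L$ on which $\omega_{\mathcal L}$ is non-degenerate, and which misses the other components of $M_0\setminus M_\pr$. Fix $x\in S^\circ$.

{\it Step 3. A limit of cotangent spaces lies in $S$.}

Take an irreducible curve in $M_0$ which passes through $x$ and meets $M_\pr$. The closure $\Gamma$ of its image in $Y$ is a curve which contains $y=q(x)$ and meets $Y_\pr$. Let $\mathcal T$ be the closure in $\Z$ of $(qp)^{-1}(\Gamma\cap Y_\pr)$. Then $T=p(\mathcal T)$ is the closure of the restriction of $T^*Y_\pr$ to $\Gamma\cap Y_\pr$. It is irreducible of dimension $r+1$, and it contains $x$.

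Choose $t\in\C[Y]$ vanishing at $y$ but not on all of $\Gamma$. Let $\Lambda$ be an irreducible component of $T\cap\{t=0\}$ through $x$. Then $\dim\Lambda=r$. Since $t$ has finitely many zeros on $\Gamma$, we have $q(\Lambda)=\{y\}$. Hence $\Lambda\subset M_0\setminus M_\pr$, and as $x\in\Lambda$ we get $\Lambda\subset S$.

{\it Step 4. The variety $\Lambda$ is isotropic.}

This is a classical argument on limits of conormal bundles (compare \cite{Kashiwara}). The fibers of $t$ on $\mathcal T\cap\Z_\pr$ are finite unions of conormal bundles of orbits, so they are isotropic. Hence $\omega\wedge dt=0$ on the smooth locus of $\mathcal T$.

Let $\mathcal T_1$ be an irreducible component of $\mathcal T\cap p^{-1}(\Lambda)$ which maps onto $\Lambda$. It is $G^0$-stable. It lies in a component of $\mathcal T$ on which $t$ is not constant. Blow up $\mathcal T_1$ in that component and resolve the singularities. We obtain a smooth variety with a prime divisor $F$ that dominates $\mathcal T_1$. Near a general point of $F$ we can write $t=s^k$, where $s$ is a local analytic equation of $F$ and $k\geq1$. Then $\omega\wedge ds=0$, so $\omega$ restricts to zero on $F$, and hence on the smooth locus of $\mathcal T_1$.

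By Lemma \ref{lem-descent}, $\omega_{\mathcal L}$ vanishes on a dense open subset of $\Lambda\cap S^\circ$. We have found an isotropic subvariety of dimension $r$ in a symplectic variety of dimension $2r-2$, which is absurd.
\end{proof}

\subsection{Normality of the principal isotropy group}\hfill

Call an $H$-module {\it orthogonal} if it has a non-degenerate invariant symmetric bilinear form. This means that each irreducible module occurs as often as its dual, and that those of symplectic type have even multiplicity. So if $A\oplus A'$ and $A$ are orthogonal, then $A'$ is orthogonal too.

\begin{prop}\label{prop-normal}
If the $\bar G$-module $\bar V$ is $2$-large, then $H$ is normal in $G$.
\end{prop}

\begin{proof}
The Lie algebra of $N$ is $\mathfrak n=\mathfrak h+\g^H$. Let $\mathfrak m$ be an $H$-stable complement to $\mathfrak n$ in $\g$. Then $\mathfrak m^H=0$. The $H$-modules $\g$, $\mathfrak h$ and $\mathfrak n/\mathfrak h$ are orthogonal, hence so is $\mathfrak m$. We first show that $\mathfrak m=0$.

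On $\V^H$ the map $\mu$ takes $H$-fixed values. So $\bar\Z=\Z\cap\V^H$ is, as a set, the zero fiber of the moment map of $\bar V$. It is irreducible, and by \eqref{eq-large} and Lemma \ref{lem-principal} its points with $v\notin V_\pr$ form a closed subset of codimension at least two.

Choose a maximal compact subgroup of $G$ containing one of $H$. Let $\theta$ be the corresponding antiholomorphic involution of $G$, so that $\theta(H)=H$. An invariant Hermitian form gives an antilinear isomorphism $c:V\to V^*$ with $c(gv)=\theta(g)c(v)$. The involution $(v,\xi)\mapsto (c^{-1}\xi,cv)$ preserves $\bar\Z$. Hence, outside a closed subset of codimension at least two in $\bar\Z$, both $v$ and $c^{-1}\xi$ lie in $V^H\cap V_\pr$. At such a point $G_v=G_\xi=H$.

For $(v,\xi)\in\bar\Z$ consider the $H$-invariant bilinear form
$$\beta_{v,\xi}(x,x')=\langle x\xi,x'v\rangle\qquad (x,x'\in\mathfrak m).$$
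It is symmetric, because $\langle \xi,[x,x']v\rangle=0$. We claim that it is non-degenerate when $v\in V_\pr$ and $G_\xi=H$.

Let $\mathfrak r$ be its radical. The modules $\mathfrak m$ and $\mathfrak m/\mathfrak r$ are orthogonal, so $\mathfrak r$ is orthogonal. The subspace $\mathfrak r\xi\subset V^*$ annihilates $\mathfrak mv$ by definition. It also annihilates $\mathfrak nv\subset V^H$, since $\mathfrak r^H=0$. So $x\mapsto x\xi$ embeds $\mathfrak r$ in $(V/\g v)^*$, and in fact in $U^*$, with the notation of \eqref{eq-slice}. If $\mathfrak r\neq0$, then $U$ has a non-zero orthogonal direct summand, and therefore a non-constant quadratic invariant. This contradicts \eqref{eq-slice} and proves the claim.

Thus the zero set of the regular function $\det\beta_{v,\xi}$ has codimension at least two in $\bar\Z$, so it is empty. But $\beta_{0,0}=0$. Therefore $\mathfrak m=0$, that is, $G^0\subset N$.

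Now $V^H$ is $G^0$-stable and meets every closed $G$-orbit. So $V^H\git G^0$ is a closed subvariety of dimension $r$ in the irreducible variety $V\git G^0$, and the two are equal. Hence $V^H$ contains every closed $G^0$-orbit, and so every closed $G$-orbit. Take $v\in V^H\cap V_\pr$. For each $g\in G$ we have $gv\in V^H$, that is, $H\subset gHg^{-1}$. So $H$ is normal.
\end{proof}

\section{Algebras of radial components}

We write $D^k$ for the differential operators of order at most $k$, and $\sigma_k$ for the symbol of order $k$. The algebra of radial components is
$$\R=\delta(D(V)^G)\subset D(Y).$$
It is filtered by the order of operators on $Y$.

\subsection{Symbols}\hfill

\begin{lemma}\label{lem-smooth}
Let $X$ be a smooth affine $G$-variety such that $X\git G$ and the quotient map are smooth. Then $\delta(D^k(X)^G)=D^k(X\git G)$ for all $k$.
\end{lemma}

\begin{proof}
The tangent bundle of $X$ maps onto the pull-back of that of $X\git G$. Taking invariant sections, we see that vector fields lift. The space $D^k(X\git G)$ is spanned by the products of a function with at most $k$ vector fields.
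\end{proof}

The symbols embed $\gr D(Y)$ in the Poisson algebra $\C[T^*Y_\reg]$. Since $\gr D(V)^G=\C[\V]^G$, the map $\delta$ induces a graded Poisson homomorphism
$$\rho:\C[\V]^G\longrightarrow \C[T^*Y_\reg].$$
It is given by
\begin{equation}\label{eq-rho}
\rho(F)(y,\eta)=F(v,\eta\circ d\pi_v)\qquad\text{for any } v\in\pi^{-1}(y).
\end{equation}
We denote the image of $\rho$ by $B$, and the normalization of $B$ by $\widetilde B$. By \eqref{eq-rho}, $\rho$ factors through $\C[M]$. When $H=\{1\}$ we have $B=\C[M_0]$.

Fix a non-zero $h\in \C[Y]$ which vanishes on $Y\setminus Y_\pr$. Lemma \ref{lem-smooth} applies over the open set $Y_h$. So $B_h=\C[T^*Y_h]$, and in particular $B$ has dimension $2r$ and fraction field $\C(T^*Y_\reg)$. Moreover $D^k(Y)$ is a finitely generated $\C[Y]$-module, so for each $k$ there is an $m$ with
\begin{equation}\label{eq-conductor}
h^mD^k(Y)\subset\R .
\end{equation}

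Let $\bar B$ be the algebra attached in the same way to the $\bar G$-module $\bar V$. If $v\in \bar V$, the covector $\eta\circ d\pi_v$ is fixed by $H$. So \eqref{eq-rho} shows that $\rho$ factors through the restriction to $\V^H$, and
\begin{equation}\label{eq-BB}
B\subset \bar B .
\end{equation}

\subsection{Integrality of the symbols of radial components}\hfill

The algebra $\gr\R$ may be larger than $B$, since $\delta$ can lower the order. The next theorem controls the difference.

\begin{theorem}\label{th-integral}
For every $G$-module $V$ we have $B\subset\gr\R\subset\widetilde B$. In particular $\gr\R$ is a finitely generated algebra.
\end{theorem}

\begin{proof}
The first inclusion is clear. For $i\geq0$ put
$$C_i=\bigoplus_{k\geq0}\sigma_k\bigl(D^k(Y)\cap\delta(D^{k+i}(V)^G)\bigr).$$
The union of the $C_i$ is $\gr \R$. Taking products and commutators with elements of $D(V)^G$ shows that $BC_i\subset C_i$ and $\{B,C_i\}\subset C_i$.

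Each $C_i$ is a finitely generated $B$-module. Indeed, the Rees algebra $\bigoplus_m D^m(V)^G\hbar^m$ is noetherian, and the elements $P\hbar^m$ with $\delta(P)\in D^{m-i}(Y)$ span a left ideal in it. The map $P\hbar^m\mapsto\sigma_{m-i}(\delta(P))$ sends this ideal onto $C_i$. It is linear with respect to the natural homomorphism from the Rees algebra onto $B$.

Let $\mathfrak p$ be a prime of height one in $\widetilde B$, with valuation $\nu$. The prime $\mathfrak p\cap B$ defines a subvariety of $M$ of odd dimension $2r-1$. By Proposition \ref{prop-leaves} it is not a Poisson ideal. So there is $b\in B$ such that the derivation $\partial=\{b,\cdot\}$ does not preserve $\mathfrak p\cap B$. By Seidenberg's theorem (\cite{Seidenberg}), $\partial$ preserves $\widetilde B$. It therefore preserves the discrete valuation ring $\widetilde B_{\mathfrak p}$, but not its maximal ideal. So it sends a uniformizer to a unit, and $\nu(\partial c)=\nu(c)-1$ whenever $\nu(c)<0$.

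Now $C_i$ is stable under $\partial$, and $\nu$ is bounded below on $C_i$. Hence $\nu\geq0$ on $C_i$. This holds for every $\mathfrak p$, so $C_i\subset\widetilde B$.
\end{proof}

\begin{cor}\label{cor-finite}
If $D(Y)$ is finitely generated as a left or as a right $\R$-module, then $\gr D(Y)\subset\widetilde B$.
\end{cor}

\begin{proof}
Let $P_1,\dots,P_s\in D^k(Y)$ be generators, and take $m$ as in \eqref{eq-conductor}. Then $h^{m+k}P_j\in\R$. Also $P_jh^{m+k}\in h^mD^k(Y)\subset\R$. So $D(Y)h^{m+k}\subset\R$ in the left case, and $h^{m+k}D(Y)\subset\R$ in the right case. In both cases Theorem \ref{th-integral} gives $h^{m+k}\gr D(Y)\subset\widetilde B$. Thus the ring $\gr D(Y)$ is a finite $B$-module, and it lies in $\widetilde B$.
\end{proof}

\section{The lifting theorem}

We now examine the consequences of the inclusion $\gr D(Y)\subset\widetilde B$.

\subsection{Smooth points of the quotient}\hfill

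The following lemma is a form of Schwarz's obstruction from strata of codimension one.

\begin{lemma}\label{lem-reg}
If $\gr D(Y)\subset \widetilde B$, then $Y_\reg=Y_\pr$. In particular $Y\setminus Y_\pr$ has codimension at least two.
\end{lemma}

\begin{proof}
Let $y\in Y_\reg\setminus Y_\pr$, and let $Gv$ be the closed orbit over $y$. By Lemma \ref{lem-principal} there is a non-zero $\eta\in T_y^*Y$ with $\eta\circ d\pi_v=0$. By \eqref{eq-rho}, every element of $B$ which is homogeneous of positive order vanishes at $(y,\eta)$. The same then holds in $\widetilde B$, as one sees from a homogeneous equation of integral dependence. But $y$ is a smooth point of the affine variety $Y$, so some derivation of $\C[Y]$ has a symbol which is non-zero at $(y,\eta)$. This is a contradiction. The last assertion holds because $Y$ is normal.
\end{proof}

\subsection{Divisors over the non-principal locus}\hfill

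We use the standard theory of good filtrations and of equivariant $D$-modules (\cite{HTT}). Let $E$ be an irreducible closed subvariety of $\V\git G$, and let $A$ be a finitely generated left $D(V)^G$-module. Choose a good filtration on $A$, and let
$$m_E(A)\in\{0,1,2,\dots,\infty\}$$
be the length of $\gr A$ at the generic point of $E$. It does not depend on the filtration, and it is additive in short exact sequences.

\begin{prop}\label{prop-divisor}
Suppose that $H=\{1\}$ and that $\gr D(Y)\subset\widetilde B$. Then
$$\dim(M_0\setminus M_\pr)\leq 2r-2.$$
\end{prop}

\begin{proof}
Assume that $M_0\setminus M_\pr$ has an irreducible component $E$ of dimension $2r-1$. By \eqref{eq-open-leaf}, $E$ meets $M_0^\circ$. Write $D=D(Y)$, let $J$ be the kernel of $\delta$, and put $I=(D(V)\g)^G\subset J$. Since $\gr D$ is a finite $B$-module, $D$ is a finitely generated left $D(V)^G$-module, and the order filtration on it is good.

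{\it Step 1. We have $m_E(J/I)=m_E(D/\R)=0$.}

Give $I$ and $J$ the filtrations induced from $D(V)^G$. Then $\gr I$ contains the ideal of the scheme $M$, and $\gr J$ is contained in $\ker\rho$. So $\gr(J/I)$ is a subquotient of the ideal of $M_0$ in $\C[M]$. Likewise $\gr (D/\R)$ is a subquotient of $\widetilde B/B$. Both modules vanish on $M_0^\circ$, which is a smooth open subset of $M$.

{\it Step 2. Let $f,g\in\C[Y]$ be non-zero, and suppose that their common zero set has codimension at least two. Then $m_E(D/(Df+Dg))=0$.}

The module $A=D/Df$ has $\gr A=\gr D/f\gr D$. As $E$ is a divisor in $M_0$ and $f\neq0$, the number $m_E(A)$ is finite. Since $f$ and $g$ commute, right multiplication by $g$ is an endomorphism of $A$.

This endomorphism is injective. Indeed, suppose that $Pg=Qf$ with $P,Q\in D$. The differential operator $Pf^{-1}=Qg^{-1}$ maps $\C[Y]$ into $\C[Y]_f\cap \C[Y]_g$, which equals $\C[Y]$ by normality. So it belongs to $D$, and $P\in Df$.

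By additivity, the cokernel $D/(Df+Dg)$ has multiplicity $m_E(A)-m_E(A)=0$.

{\it Step 3. For $f,g$ as in Step 2,}
\begin{equation}\label{eq-negligible}
m_E\bigl(D(V)^G/(I+D(V)^Gf+D(V)^Gg)\bigr)=0 .
\end{equation}

The module $(Df+Dg)/(\R f+\R g)$ is a quotient of $(D/\R)^2$. By Steps 1 and 2, $D/(\R f+\R g)$ has multiplicity zero along $E$. So does its submodule $\R/(\R f+\R g)$. The module in \eqref{eq-negligible} maps onto the latter, and the kernel is a quotient of $J/I$. Step 1 gives the claim.

{\it Step 4. An equivariant $D$-module supported outside $V_\pr$.}

Partition $V\setminus V_\pr$ into finitely many smooth, $G$-stable, locally closed subvarieties, on each of which the orbits have constant dimension. For one of them, say $\Sigma$, the image under $p$ of
$$\Z_\Sigma=\{(v,\xi)\in\Z\,|\,v\in\Sigma\}$$
contains a dense subset of $E\cap M_0^\circ$.

The vector fields of $\g$ span an involutive subbundle of $T\Sigma$. Hence $\mathcal D_\Sigma/\mathcal D_\Sigma\g$ is a $G$-equivariant coherent $\mathcal D_\Sigma$-module whose characteristic variety is the annihilator of this subbundle. The variety $\Sigma$ is closed in the open set $V^\circ=V\setminus(\overline\Sigma\setminus\Sigma)$. Let $\mathcal N^\circ$ be the direct image of $\mathcal D_\Sigma/\mathcal D_\Sigma\g$ on $V^\circ$. It is equivariant and coherent, and its characteristic variety is $\Z_\Sigma$.

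As $V^\circ$ is quasi-affine, $\mathcal N^\circ$ is generated by a finite dimensional $G$-stable space of global sections. Let $\mathcal N$ be the $D(V)$-submodule of $\Gamma(V^\circ,\mathcal N^\circ)$ generated by this space. It is equivariant, it has a $G$-stable good filtration, and the support of $\gr\mathcal N$ contains $\Z_\Sigma$. Since $G$ is reductive, $\gr(\mathcal N^G)=(\gr\mathcal N)^G$ is a finitely generated $\C[\V]^G$-module.

Let $z\in\Z_\Sigma$ with $p(z)\in M_0^\circ$. The orbit $Gz$ is closed and free. So the restriction of $\gr\mathcal N$ to $Gz$ is a non-zero quotient of $\gr\mathcal N$ which is generated by its invariants. Therefore $p(z)$ is in the support of $(\gr\mathcal N)^G$. These points include a dense subset of $E$, and so
\begin{equation}\label{eq-large-module}
m_E(\mathcal N^G)\neq0 .
\end{equation}

{\it Step 5. Conclusion.}

By Lemma \ref{lem-reg} we can choose $f$ and $g$ as in Step 2 which vanish on $Y\setminus Y_\pr$. They vanish on $\Sigma$, so every element of $\mathcal N$ is killed by a power of $f$ and by a power of $g$. After replacing $f$ and $g$ by suitable powers, we may assume that they kill a finite set of generators of the $D(V)^G$-module $\mathcal N^G$. These generators are also killed by $I$, because $\mathcal N$ is equivariant. So $\mathcal N^G$ is a quotient of a finite direct sum of copies of the module in \eqref{eq-negligible}. This contradicts \eqref{eq-large-module}.
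\end{proof}

\subsection{The main theorem}\hfill

\begin{theorem}\label{th-main}
Let $V$ be a module over a reductive group $G$, with principal isotropy group $H$ and quotient $Y=V\git G$. The following conditions are equivalent.

$i)$ The map $\delta:D(V)^G\to D(Y)$ is surjective.

$ii)$ $\delta(D^k(V)^G)=D^k(Y)$ for all $k\geq0$.

$iii)$ $D(Y)$ is finitely generated as a left, or as a right, module over $\delta(D(V)^G)$.

$iv)$ The map $\rho:\C[V\oplus V^*]^G\to\C[T^*Y_\reg]$ is surjective.

$v)$ The symbol of every differential operator on $Y$ is integral over the image of $\rho$.

$vi)$ $H$ is normal in $G$, and $V^H$ is a $2$-large $G/H$-module.
\end{theorem}

\begin{proof}
$vi)\Rightarrow iv)\Rightarrow ii)$. This part is Schwarz's theorem; we recall the argument (compare \cite{Fu-Liu}). As $H$ is normal, $V^H$ is a direct summand of the $G$-module $V$. So every invariant on $\V^H$ extends to $\V$, and $B=\bar B$. We may therefore assume that $H=\{1\}$ and that $V$ is $2$-large. Then $\Z$ is normal, and $\Z\setminus\Z_\pr$ has codimension at least two. Hence
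$$\C[\Z]^G=\C[\Z_\pr]^G=\C[T^*Y_\pr]\supset\C[T^*Y_\reg],$$
which proves $iv)$. Under $iv)$, the symbol of any $P\in D^k(Y)$ lifts to $D^k(V)^G$, and $ii)$ follows by induction on $k$.

$ii)\Rightarrow i)\Rightarrow iii)$. These are obvious.

$iii)\Rightarrow v)$. This is Corollary \ref{cor-finite}.

$v)\Rightarrow vi)$. By \eqref{eq-BB}, condition $v)$ also holds for the $\bar G$-module $\bar V$. This module has the same quotient $Y$, and its principal isotropy group is trivial by Lemma \ref{lem-principal}. Proposition \ref{prop-divisor} and Theorem \ref{th-geometric} show that $\bar V$ is $2$-large. By Proposition \ref{prop-normal}, $H$ is normal, and then $\bar G=G/H$.
\end{proof}

\begin{rem}
The equivalence of $iv)$ and $vi)$ is a converse to the theorem of Fu and Liu (\cite{Fu-Liu}), which identifies the Hamiltonian reduction of a $2$-large action with the affine closure of $T^*Y_\reg$.
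\end{rem}

\section{Consequences and examples}

\subsection{Smooth affine varieties}\hfill

The reduction to slices used in the next proof goes back to \cite{Schwarz}.

\begin{theorem}\label{th-varieties}
Let $X$ be a smooth irreducible affine $G$-variety. The following conditions are equivalent.

$i)$ The map $\delta:D(X)^G\to D(X\git G)$ is surjective.

$ii)$ $\delta(D^k(X)^G)=D^k(X\git G)$ for all $k\geq0$.

$iii)$ For every closed orbit $Gx$, the slice representation of $G_x$ on $T_xX/\g x$ satisfies condition $vi)$ of Theorem \ref{th-main}.
\end{theorem}

\begin{proof}
For $0\leq k\leq\infty$, let $Q_k(X)$ be the cokernel of $D^k(X)^G\to D^k(X\git G)$, where $D^\infty=D$. It is a left $\C[X\git G]$-module, and its formation commutes with \'etale base change on $X\git G$.

Let $L\subset G$ be reductive and let $S$ be a smooth affine $L$-variety. Then $Q_k(G\times_LS)=Q_k(S)$. To see this, apply Lemma \ref{lem-smooth} to the principal bundles $G\times S\to G\times_LS$ and $G\times S\to S$, and take invariants under the remaining group. The two images of $\delta$ both coincide with the image of $D^k(G\times S)^{G\times L}$.

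By the slice theorem, the stalk of $Q_k(X)$ at the image of a closed orbit $Gx$ is therefore zero if and only if the stalk of $Q_k(W)$ at the origin is zero, where $W=T_xX/\g x$. As $Q_k(W)$ is graded, this is equivalent to $Q_k(W)=0$. It remains to apply Theorem \ref{th-main} to each $W$.
\end{proof}

\subsection{Subgroups and direct sums}\hfill

\begin{cor}\label{cor-faithful}
Let $V$ be a faithful $G$-module. Suppose either that $H$ is finite, or that $V$ is irreducible and $Y$ is not a point. Then $\delta$ is surjective if and only if $H=\{1\}$ and $V$ is $2$-large.
\end{cor}

\begin{proof}
Suppose that $\delta$ is surjective, so that $H$ is normal. If $H$ is finite, all orbits in $V_\pr$ are closed with stabilizer $H$, and $V^H=V$. In the second case $V^H$ is a non-zero submodule, and again $V^H=V$. So $H=\{1\}$, and $V$ is $2$-large. The converse is part of Theorem \ref{th-main}.
\end{proof}

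\begin{cor}\label{cor-heredity}
Let $V$ be a faithful $G$-module with finite principal isotropy group, for which $\delta$ is surjective. Then $\delta$ is surjective for the $L$-module $V\oplus W$, for every reductive subgroup $L\subset G$ and every $L$-module $W$.
\end{cor}

\begin{proof}
By Corollary \ref{cor-faithful}, $H=\{1\}$ and $V$ is $2$-large. The $L$-orbits in $V_\pr\times W$ are closed and free, so they are principal. In the zero fiber of the moment map of $(L,V\oplus W)$, consider the closed cone defined by $v\notin V_\pr$. Cutting it by $2\dim W+\dim G-\dim L$ homogeneous equations gives $\Z\setminus\Z_\pr$, whose dimension is at most $2n-\dim G-2$. So the cone has dimension at most $2\dim(V\oplus W)-\dim L-2$. By \eqref{eq-large}, the $L$-module $V\oplus W$ is $2$-large.
\end{proof}

\subsection{Examples}\hfill

\begin{example}
Suppose that $\C[V]^G=\C[\Delta]$, where $\Delta$ is homogeneous of degree $d\geq2$. This happens for the derived group acting on a multiplicity free space with a one dimensional quotient, when its invariant is not linear. Here $Y$ is a line with coordinate $t$, and $0\notin Y_\pr$. Let $\tau$ be the symbol of $d/dt$. Up to scalars, $\rho$ sends $\Delta$, the Euler operator and the dual invariant $\Delta^*(\partial)$ to $t$, $t\tau$ and $t^{d-1}\tau^d$. These generate the ring of a Kleinian singularity of type $A_{d-1}$, which is quantized by the radial algebras of \cite{Levasseur} and \cite{Rubenthaler}. The symbol $\tau$ is not integral over this ring, as Lemma \ref{lem-reg} predicts.
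\end{example}

\begin{example}\label{ex-grass}
Let $SL(m,\C)$ act on the $m\times k$ matrices, where $k\geq m\geq2$. The quotient is the cone over a Grassmannian, and $H=\{1\}$. The principal matrices are those of rank $m$. For $1\leq s\leq m$, the matrices of rank $m-s$ have codimension $s(k-m+s)$, and their stabilizers have dimension $sm-1$. So the module is $2$-large if and only if $s(k-2m+s)\geq1$ for all $s$, that is, if and only if $k\geq2m$. Theorem \ref{th-main} shows that $\delta$ is surjective exactly in this range (compare \cite{Schwarz}).

For $m+2\leq k<2m$ the quotient has an isolated singularity, and $V\setminus V_\pr$ has codimension at least three. The only obstruction is then the size of the stabilizers of the matrices of lower rank.
\end{example}

\begin{example}
Let $L$ be any reductive group, let $m\geq 2$, and let $W$ be an $L$-module with $m\leq \dim W<2m$. Let $G$ be the image of $SL(m,\C)\times L$ in $GL(\C^m\otimes W)$, and suppose that its principal isotropy group is finite. Then $\delta$ is not surjective for $G$. Otherwise it would be surjective for the subgroup $SL(m,\C)$, by Corollary \ref{cor-heredity}, contrary to Example \ref{ex-grass}.
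\end{example}

\end{document}
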